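\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\LG}{\mathfrak{g}}
\newcommand{\LM}{\mathfrak{m}}
\newcommand{\LU}{\mathfrak{u}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\til}{\tilde}
\newcommand{\bsl}{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fp}{fp}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Shalika germs as Fourier transforms of nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a reductive group over a $p$-adic field, with no assumption on $p$, we show that on elliptic elements the Shalika germ of a nilpotent orbit is the Fourier transform of a measure on the stable orbit containing it. The density of this measure grows at most like a power of a logarithm, and it is invariant when the orbit is rigid. The measure is computed by a finite formula. At very elliptic elements the formula is an explicitly weighted count of points on Hessenberg varieties, which sharpens a theorem of Tsai. It also expresses each coefficient in the local character expansion of any supercuspidal representation as an integral of a matrix coefficient over one stable unipotent class.
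\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In this article $F$ is a finite extension of $\mathbb{Q}_p$, with uniformizer $\varpi$ and residue field $k$ of order $q$, and $\G$ is a connected reductive group over $F$. We assume nothing about $p$ or about the ramification of $\G$. We write $G$ and $\LG$ for the $F$-points of $\G$ and of its Lie algebra, $A$ for those of the maximal split central torus, and $gX$ for $\Ad(g)X$. Fix a non-degenerate invariant symmetric form $\langle\cdot,\cdot\rangle$ on $\LG$ and a non-trivial character $\psi$ of $F$, and put $\hat h(N)=\int_\LG h(X)\psi(\langle X,N\rangle)dX$.

A nilpotent $G$-orbit $\CO$ carries an invariant measure $\mu_\CO$, which is finite on compact subsets of $\LG$ \cite{Ra72}. The {\it stable orbit} $\CO^\st$ is the set of $F$-points of the geometric orbit of $\CO$. It is a finite union of orbits $\CO'$, and we give it the measure $\mu=\sum\mu_{\CO'}$. Call $X\in\LG$ {\it elliptic} if it lies in no proper parabolic subalgebra defined over $F$, and for such $X$ put $\mu_X(f)=\int_{G/A}f(gX)dg$. The {\bf Shalika germs} $\Gamma_\CO(X)$ are defined by the expansion \cite{Sh72,HC99}
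\[
\mu_X(f)=\sum_\CO\Gamma_\CO(X)\mu_\CO(f),
\]
valid when $f$ is invariant under a sufficiently large lattice. The germs at the remaining regular semisimple elements come from Levi subgroups by parabolic descent. Similarly, the character of an irreducible representation $\pi$ equals $\sum_\CO c_\CO(\pi)\hat\mu_\CO$ near the identity \cite{HC99}. For very supercuspidal $\pi$, the $c_\CO(\pi)$ are Shalika germs times the formal degree \cite{KM06}.

For general groups, the germs of the zero, regular and subregular orbits were studied by Rogawski \cite{Ro81}, Shelstad \cite{She89} and Hales \cite{Ha92}. For tame elements of $GL_n$ all germs are known, by Waldspurger \cite{Wa89} and Kivinen and Tsai \cite{KT}. Our starting point is the theorem of Tsai \cite[Theorem 3.9]{Ts22}, which treats all orbits at {\it very elliptic} elements, under tameness and other hypotheses on $p$. It writes $\Gamma_\CO$ as a sum over the bounded polyhedra of a hyperplane arrangement. Each term is a point count on a cover of a Hessenberg variety of \cite{GKM06}, multiplied by a constant defined through the asymptotics of a lattice sum. For large $p$ there are also inductive procedures for other elements and for tame supercuspidal characters, due to Tsai \cite{Ts15} and Spice \cite{Sp}.

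Our main result, Theorem \ref{mainthm}, holds for all elliptic elements and all $p$. It gives a locally constant function $\rho_\CO$ on $\CO^\st$, independent of $X$, such that
\begin{equation}\label{intro1}
\Gamma_\CO(X)=\int_{\CO^\st}\rho_\CO(N)\,\psi(\langle X,N\rangle)\,d\mu(N).
\end{equation}
The integral is taken over the part of $\CO^\st$ in any large lattice. The weight $\rho_\CO$ grows at most like a power of a logarithm. If $\CO$ is rigid, that is, not induced, then $\rho_\CO$ is $G$-invariant, and so on the elliptic set $\Gamma_\CO$ is a linear combination of the $\hat\mu_{\CO'}$ with $\CO'\subset\CO^\st$. For the minimal orbit of a split adjoint simple group not of type $A$ we evaluate $\rho_\CO$ as a product (Theorem \ref{minimal}). The same weights give (Corollary \ref{super})
\begin{equation}\label{intro2}
c_\CO(\pi)=\deg(\pi)\int_{\CO^\st}\rho_\CO(N)\,m(\exp N)\,d\mu(N)
\end{equation}
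for every irreducible supercuspidal representation $\pi$ of a semisimple group, where $m$ is a matrix coefficient with $m(1)=1$.

For $\CO=\{0\}$ these are the theorems of Harish-Chandra and Rogawski on the constant term. Arthur's work \cite{Ar87,Ar88} expresses supercuspidal characters near the identity through weighted unipotent orbital integrals, with weighted germs as coefficients; see \cite{Wa95} for weighted orbital integrals on Lie algebras. What we add is that a single stable orbit is responsible for each coefficient, and that its contribution is given by a finite formula. Ellipticity cannot be dropped in (\ref{intro1}), because $\Gamma_{\{0\}}$ vanishes at non-elliptic regular elements. Nor can $\rho_\CO$ always be invariant: for the regular orbit of $PGL_2$, $\hat\mu_\CO$ vanishes on the elliptic set and $\Gamma_\CO$ does not.

The finite formula is Theorem \ref{finite}. For a very elliptic element $\phi$ of a Moy--Prasad quotient, it gives the mean of $\Gamma_\CO$ over the lifts of $\phi$ as
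\[
\sum_{v\in\V(\CO)}\ \sum_{l\in\mathbf{H}_v(\phi)(k)}(\text{an explicit weight})
\]
(Theorem \ref{hess}). Under the hypotheses of \cite{Ts22} all lifts have the same germs. Here $\V(\CO)$ is a set of vertices of Tsai's arrangement, and $\mathbf{H}_v(\phi)$ is a Hessenberg variety. Thus polyhedra of positive dimension are no longer needed, the constants are evaluated, and the hypotheses on $p$ disappear.

From \cite{Ts22} we take the sum over double cosets, the arrangement, the function $\tau$ below and the bound it gives on dimensions of orbits. We localize the sum at the vertices, in the manner of Brion's formula \cite{Br88}. We then extend it to non-elliptic data by a finite part due to Berline and Vergne \cite{BV07} and to Guo, Paycha and Zhang \cite{GPZ20}. The extension is not invariant, but as with Arthur's distributions its failure to be invariant comes from Levi subgroups. This allows us to prove (\ref{intro1}) by induction.

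The article is arranged as follows. In 2.1 and 2.2 we write orbital integrals as lattice sums. We localize them in 2.3 and study the finite part in 2.4. In 3.1 we deduce the finite formula, and in 3.2 we specialize it to very elliptic elements. We prove (\ref{intro1}) and (\ref{intro2}) in 3.3 and treat the minimal orbit in 3.4. The appendix records where characteristic zero is used.

\section{An expansion of orbital integrals}

\subsection{Cuspidal functions}

Fix a maximal split torus $\mathbf{S}$, with roots $\Phi$ and Weyl group $W$. Let $\LG_\alpha$, for $\alpha\in\Phi\cup\{0\}$, be its weight spaces, and put $d_\alpha=\dim\LG_\alpha$. We fix Haar measures on these spaces and use product measures on their sums. Put $\Lambda=X_*(\mathbf{S})/X_*(\mathbf{A})$ and $\V=\Lambda\otimes\R$. Each $v\in\V$ gives a grading $\LG_v(i)=\bigoplus_{\alpha(v)=i}\LG_\alpha$. For $u\in\Lambda$, the element $a(u)=u(\varpi^{-1})\in G/A$ acts on $\LG_\alpha$ by $\varpi^{-\alpha(u)}$. For $f\in C_c^\infty(\LG)$ put $f_n(X)=f(\varpi^{2n}X)$, so that $\mu_\CO(f_n)=q^{n\dim\CO}\mu_\CO(f)$.

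\begin{lemma}\label{tail}
Given $h,f\in C_c^\infty(\LG)$, there is a constant $c$ with the following property. Let $t$ act on each $\LG_\alpha$ by $\varpi^{-m_\alpha}$. Let $\LG=E_-\oplus E_0\oplus E_+$ be a decomposition into sums of weight spaces, with $m_\alpha\le-c$ on $E_-$ and $m_\alpha\ge c$ on $E_+$. Then $\int_\LG h(X)f(tX)dX$ equals
\[
|\det(t|E_+)|^{-1}\int_{E_0}\Big(\int_{E_-}h(X+Y)dY\Big)\Big(\int_{E_+}f(tX+Z)dZ\Big)dX.
\]
\end{lemma}

\begin{proof}
After a change of variable on $E_+$, the integrand is $h(X+Y+t^{-1}Z)f(tX+tY+Z)$. Both this and $h(X+Y)f(tX+Z)$ vanish unless $Y$ and $Z$ lie in fixed compact sets. On those sets $tY$ and $t^{-1}Z$ are small, so the two expressions agree.
\end{proof}

We call $h\in C_c^\infty(\LG)$ {\it cuspidal} if $\int_\LU h(X+Y)dY=0$ for every proper parabolic subalgebra $\LM\oplus\LU$ and every $X\in\LM$. (This is often called strongly cuspidal.) Functions supported on the open set of elliptic elements are cuspidal. Integration along $\LU$ commutes with the Fourier transforms on $\LG$ and $\LM$ up to a constant, so $h$ is cuspidal if and only if $\hat h$ is. For cuspidal $h$ put
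\[
\mu_h(f)=\int_{G/A}\int_\LG h(X)f(gX)\,dX\,dg.
\]
The inner integral has compact support in $g$. Indeed, by the Cartan decomposition it is enough to consider $g=a(u)$, for finitely many conjugates of $h$ and $f$. If $u$ is large, then so is $\alpha(u)$ for some simple root $\alpha$ of a closed chamber containing $u$. Apply Lemma \ref{tail} with $E_\pm$ the nilradicals of the two opposite maximal parabolic subalgebras given by $\alpha$.

The theorem of Howe and Harish-Chandra \cite{HC99} says the following. For compact $B\subset\LG$ there is a neighborhood of $0$ on which the Fourier transform of every invariant distribution supported in the closure of $GB$ is a linear combination of the $\hat\mu_\CO$. So there are numbers $\Gamma_\CO(h)$ with
\begin{equation}\label{Shalika}
\mu_h(f_n)=\sum_\CO\Gamma_\CO(h)\,\mu_\CO(f)\,q^{n\dim\CO}\qquad(n\gg0).
\end{equation}
Taking characteristic functions for $h$ and $f$ in the previous paragraph shows that $\mu_X(f)$ converges and is locally constant on the elliptic set. By the uniformity in the theorem just quoted, $\Gamma_\CO(X)$ is locally constant there too, and $\Gamma_\CO(h)=\int h(X)\Gamma_\CO(X)dX$ when $h$ is supported on elliptic elements.

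\subsection{Double cosets}

In the rest of this section $h$ and $f$ are arbitrary. Choose an origin in the reduced apartment of $\mathbf{S}$ and so identify it with $\V$, where $a(u)$ acts as translation by $u$. Fix an alcove $\mathfrak{c}$, with Iwahori subgroup $I$. Then $G/A=\bigsqcup_{w\in\til W}IwI$, where $\til W=N_G(S)/A(I\cap N_G(S))$. The group $\til W$ contains $\Lambda$ as a normal subgroup of finite index. Let $\Omega$ be a set of coset representatives, and write $\bar\omega\in W$ for the linear part of $\omega\in\Omega$. Denote averages over $I$ by $h^I$ and $f^I$, and put
\[
\Psi_n(w)=\int_{IwI}\int_\LG h(X)f_n(gX)\,dX\,dg=\vol(IwI)\int_\LG h^I(X)f^I_n(wX)dX.
\]
Let $F_\omega(u,n)=\Psi_n(\omega a(u))$. For $w=\omega a(u)$ we have
\begin{equation}\label{volume}
\vol(IwI)=\vol(I)\prod_\alpha[I\cap U_\alpha:I\cap U_\alpha\cap w^{-1}Iw],
\end{equation}
where $\alpha$ runs over the non-divisible roots. The factor of $\alpha$ depends only on $\omega$ and $\alpha(u)$. For $c$ large, it is $1$ if $\alpha(u)\le-c$, and a constant times $q^{(d_\alpha+2d_{2\alpha})\alpha(u)}$ if $\alpha(u)\ge c$.

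We call {\it walls} the linear forms $\alpha(u)$, $\alpha\in\Phi$, and $\alpha(u)-2n$, $\alpha\in\Phi\cup\{0\}$, on $\V\times\R_{\ge0}$. With $t_+=\max(t,0)$, put
\[
\tau(u,n)=\sum_{\alpha\in\Phi}d_\alpha\big(\alpha(u)_+-(\alpha(u)-2n)_+\big),\qquad\tau(v)=\tau(v,1).
\]
Note that $\tau(u,0)=0$. Let $\xi,\eta\in\Lambda\times\Z_{\ge0}$. Lemma \ref{tail} and (\ref{volume}) give
\begin{equation}\label{rec}
F_\omega(\xi+\eta)=q^{\tau(\eta)}F_\omega(\xi),
\end{equation}
provided that for every wall $\lambda$ with $\lambda(\eta)\ne0$, the number $\lambda(\xi)$ has the sign of $\lambda(\eta)$ and $|\lambda(\xi)|\ge c$.

A {\it vertex} is a point of $\V$ which is an intersection of hyperplanes $\alpha=0$ and $\alpha=2$. Fix an integer $\ell>0$ with $\ell v\in\Lambda$ for all vertices $v$. For a vertex $v$ and $X\in\LG_v(2)$, put
\[
h_v(X)=\int_{\LG_v(<2)}h^I(X+Y)dY,\qquad f_{v,\omega}(X)=\int_{\LG_v(>2)}f^I(\omega(X+Z))dZ.
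\]
For fixed $u$, the number $q^{-n\tau(v)}F_\omega(u+nv,n)$ is the same for all large $n\in\ell\Z$. By Lemma \ref{tail} it equals
\begin{equation}\label{local}
F_{v,\omega}(u)=\gamma_{v,\omega}(u)\int_{\LG_v(2)}h_v(X)f_{v,\omega}(a(u)X)dX,
\end{equation}
where, again for any large $n\in\ell\Z$,
\[
\gamma_{v,\omega}(u)=\vol(I\omega a(u+nv)I)\,q^{-n\tau(v)-\sum_{\alpha(v)>2}d_\alpha(\alpha(u+nv)-2n)}.
\]
For the same reasons as before, $F_{v,\omega}$ satisfies (\ref{rec}) on $\Lambda$. The walls are now the roots with $\alpha(v)\in\{0,2\}$, and $\tau$ is replaced by
\[
\tau_v(u)=\sum_{0<\alpha(v)\le2}d_\alpha\alpha(u)+\sum_{\alpha(v)=0}d_\alpha\alpha(u)_+-\sum_{\alpha(v)=2}d_\alpha\alpha(u)_+.
\]

\subsection{Localization at the vertices}

Suppose a formal series $\sum_\xi F(\xi)e^\xi$ on a lattice becomes a Laurent polynomial after multiplication by a non-zero Laurent polynomial. We define its sum to be the quotient of these two polynomials. This is well defined and linear in $F$, and all infinite lattice sums below are meant in this sense.

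Let $F$ satisfy (\ref{rec}), and let $\sigma$ be a relatively open rational simplicial cone on which each wall has constant sign. Choose lattice generators $\eta_i$ of its rays which are {\it long}, meaning that $\lambda(\eta_i)=0$ or $|\lambda(\eta_i)|\ge c$ for each wall $\lambda$. Write $\xi=\sum m_i\eta_i$. Then (\ref{rec}) applies to $\xi$ and $\eta_i$ whenever $m_i>1$, and therefore
\begin{equation}\label{box}
\sum_{\xi\in\sigma}F(\xi)e^\xi=\sum_{\xi:\ 0<m_i\le2\ \forall i}\ \frac{F(\xi)e^\xi}{\prod_{i:\,m_i>1}\big(1-q^{\tau(\eta_i)}e^{\eta_i}\big)}.
\end{equation}
The right side is a finite sum. In particular $\sum_uF_{v,\omega}(u)e^u$ is obtained by adding (\ref{box}), with $\tau_v$ for $\tau$, over all faces $\sigma$ of Weyl chambers.

\begin{theorem}\label{brion}
There is a multiple $\ell'$ of $\ell$ such that for all large $n\in\ell'\Z$,
\[
\sum_{u\in\Lambda}F_\omega(u,n)e^u=\sum_{v\ \mathrm{vertex}}q^{n\tau(v)}e^{nv}\sum_{u\in\Lambda}F_{v,\omega}(u)e^u.
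\]
\end{theorem}

\begin{proof}
The walls cut $\V\times\R_{\ge0}$ into pointed cones. Subdivide these into simplicial cones without adding rays. Each ray is spanned either by some $(v,1)$ with $v$ a vertex, or by some $(u,0)$. Choose $\ell'$ so that the generators $(\ell'v,\ell')$ are long, and sum $F_\omega(u,n)e^uz^n$ over $\Lambda\times\ell'\Z_{\ge0}$ by (\ref{box}). The result is a rational function $R$ of $z^{\ell'}$ over $\mathbb{C}(\Lambda)$, and its coefficient of $z^n$ is the left side of the theorem.

Put $y_v=q^{\ell'\tau(v)}e^{\ell'v}z^{\ell'}$. The denominators in (\ref{box}) that involve $z$ are the $1-y_v$. They are pairwise coprime, and each occurs at most once in a term. By partial fractions, the coefficient of $z^n$ for large $n$ is $\sum_vq^{n\tau(v)}e^{nv}R_v$, where $R_v$ is the value of $(1-y_v)R$ at $y_v=1$.

Only cones $\sigma$ having the ray of $(v,1)$ contribute to $R_v$. Let $\bar\sigma\subset\V$ be the image of such a cone under $(u,n)\mapsto u-nv$. The series on $\sigma$ is
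\[
\sum_{(u+nv,n)\in\sigma}q^{-n\tau(v)}F_\omega(u+nv,n)\,e^u\,y_v^{n/\ell'}.
\]
Only $u\in\bar\sigma$ occur, and for each such $u$ the coefficients are eventually $F_{v,\omega}(u)$. So multiplying by $1-y_v$ and putting $y_v=1$ gives $\sum_{u\in\bar\sigma}F_{v,\omega}(u)e^u$. This operation commutes with multiplication by the other denominators, and these stay non-zero. Hence it has the same effect on the sums of the series. The cones $\bar\sigma$ partition $\V$, which finishes the proof.
\end{proof}

\subsection{Finite parts}

Fix a $W$-invariant inner product on $\V$. We view each $u\in\V$ as a linear function on $\V^*\otimes\mathbb{C}$, so that $e^u$ is a holomorphic function. Let $\mathcal{M}$ be the span of the germs at $0$ of the form $H/(u_1\cdots u_j)$, with $H$ holomorphic and $u_1,\dots,u_j\in\V$ linearly independent. Such a germ is {\it polar} if $j\ge1$ and $H$ is a function of vectors orthogonal to all the $u_i$. The next lemma is a special case of results in \cite{GPZ20}; see also \cite{BV07}.

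\begin{lemma}\label{fp}
There is a unique linear form $\fp$ on $\mathcal{M}$ that vanishes on polar germs and sends a holomorphic germ $H$ to $H(0)$. The number $\fp(H/(u_1\cdots u_j))$ depends only on the term of degree $j$ in the Taylor series of $H$.
\end{lemma}

\begin{proof}
Write $H=H'+\sum u_iH_i$, where $H'$ is a function of vectors orthogonal to the $u_i$. Repeating this step gives
\begin{equation}\label{polar}
\frac{H}{u_1\cdots u_j}=\sum_{C\subset\{1,\dots,j\}}\frac{H_C}{\prod_{i\in C}u_i},
\end{equation}
in which every term with $C\neq\emptyset$ is polar. So $\fp$ must take the value $H_\emptyset(0)$, and this depends only on the term of degree $j$.

It remains to show that a holomorphic sum of polar germs vanishes at $0$. Taking terms of degree zero, we may suppose that a constant $b$ is a sum of polar germs with polynomial numerators. After changes of sign, all the $u_i$ that occur lie in one open half-space. Take inverse Laplace transforms. Then $b\delta_0$ is a finite sum, over non-zero subspaces $E\subset\V$, of derivatives normal to $E$ of piecewise constant densities on $E$. At a generic point of a maximal $E$ only its own terms are present, so they add up to zero. By descending induction this holds for every $E$, and so $b=0$.
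\end{proof}

For $x$ in the closure $\bar{\mathfrak{c}}$ of the alcove, define
\[
J_x(h,f)=\fp\Big(\sum_{w\in\til W}\Psi_0(w)e^{wx}\Big),\qquad Z_{v,\omega}=\sum_{u\in\Lambda}F_{v,\omega}(u)e^{\omega(x+u)}.
\]
The first sum is taken one $\Lambda$-coset at a time. By (\ref{box}), applied to the faces of Weyl chambers, both sums lie in $\mathcal{M}$. If $h$ is cuspidal the first sum is finite, so $J_x(h,f)=\mu_h(f)$. In general, Theorem \ref{brion} gives
\begin{equation}\label{expand}
J_x(h,f_n)=\sum_{v,\omega}q^{n\tau(v)}\fp\big(e^{n\bar\omega v}Z_{v,\omega}\big)\qquad(n\in\ell'\Z,\ n\gg0).
\end{equation}
By Lemma \ref{fp}, each finite part here is a polynomial in $n$ of degree at most $\dim\V$, with constant term $\fp Z_{v,\omega}$.

For a Levi subgroup $M\supset S$ we define $J^M_y$ in the same way. We use $I\cap M$, and the origin and inner product induced on the reduced apartment of $M$, which is a quotient of $\V$.

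\begin{theorem}\label{change}
Let $x,x'\in\bar{\mathfrak{c}}$.

(1) If $g\in G$ fixes $x$, then $J_x(h\circ\Ad(g),f)=J_x(h,f)$.

(2) The difference $J_{x'}(h,f)-J_x(h,f)$ is a finite linear combination of terms $J_y^M(h',f')$. Here $\LM\oplus\LU$ and $\LM\oplus\LU^-$ are opposite proper parabolic subalgebras, and for some $w\in\til W$,
\[
h'(X)=\int_\LU h^I(w^{-1}(X+Y))dY,\qquad f'(X)=\int_{\LU^-}f^I(X+Y)dY.
\]
The coefficients and the data $(M,\LU,w,y)$ do not depend on $h$ or $f$.
\end{theorem}

\begin{proof}
Each $I$-orbit in the building meets the apartment in exactly one point. So the coefficient of $e^z$ in the series defining $J_x$ is an integral over $\{g\,|\,gx\in Iz\}$. This set is invariant on the right under the stabilizer of $x$, which proves (1).

For (2), fix a coset $\Lambda w$. Put $F(u)=\Psi_0(a(u)w)$, $R=\sum_uF(u)e^{wx+u}$ and $b=wx'-wx$. The coset contributes $\fp R$ to $J_x$ and $\fp(e^bR)$ to $J_{x'}$. For a face $C$ of a Weyl chamber, let $\V_C$ be its span and $\Lambda_C=\Lambda\cap\V_C$. Let $M$ be the centralizer of $\V_C$, and let $\LU$ be the sum of the root spaces that are negative on $C$. Write $\Psi_C(w)$ for the eventual value of $\Psi_0(a(u)w)$ as $u\in\Lambda_C$ moves deep into $C$. It exists by (\ref{rec}) and is invariant under $\Lambda_C$. Put
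\[
R_C=\sum_{u\in\Lambda/\Lambda_C}\Psi_C(a(u)w)e^{wx+u},
\]
a germ on the complex dual of $\V/\V_C\cong\V_C^\perp$. We claim that
\begin{equation}\label{shift}
\fp(e^bR)=\sum_C\kappa_C(b)\fp R_C,
\end{equation}
where $\kappa_{\{0\}}=1$, and $\kappa_C(b)$ depends only on $C$ and on the orthogonal projection $b_C$ of $b$ to $\V_C$.

Choose a long generator $\eta_i$ for each ray of the Weyl fan. Let $\eta_C$ be the product of the generators of $C$, and let $i_C$ be the index in $\Lambda_C$ of the lattice they span. Let $R^\sigma$ be the part of $R$ with $u$ in a face $\sigma$. The denominators in (\ref{box}) are the $1-e^{\eta_i}$, so (\ref{polar}) gives $R^\sigma=\sum_CH^\sigma_C/\eta_C$, where $C$ runs over the faces of $\sigma$. A polar germ in the variables $\V_C$ stays polar when multiplied by a holomorphic function of the variables $\V_C^\perp$. Hence
\[
\fp(e^bR^\sigma)=\sum_C\fp(e^{b_C}/\eta_C)\,H^\sigma_C(0).
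\]
Now restrict $\eta_CR^\sigma$ to the subspace where $\V_C$ vanishes. The terms of faces not containing $C$ disappear, and those of strictly larger faces restrict to polar germs. So the finite part of the restriction is $H_C^\sigma(0)$. On the other hand, (\ref{box}) shows that the restriction is $(-1)^{\dim C}i_C$ times the part of $R_C$ with $u\in\sigma+\V_C$. As $\sigma$ runs over the cones having $C$ as a face, the sets $\sigma+\V_C$ partition $\V$. This proves (\ref{shift}), with $\kappa_C(b)=(-1)^{\dim C}i_C\fp(e^{b_C}/\eta_C)$. This number is unchanged when the $\eta_i$ are rescaled, so it is independent of $h$ and $f$.

Sum (\ref{shift}) over the cosets $\Lambda w$. The terms with $C=\{0\}$ give $J_x(h,f)$. For any other $C$, let $\til W_M$ be the image of $N_M(S)$ in $\til W$. Its linear parts are isometries fixing $\V_C$ pointwise, so $b_C$ depends only on $\til W_Mw$. Choose $w$ in this coset with $wIw^{-1}\cap M=I\cap M=:I_M$. Let $m=a(u)m_0$ with $m_0\in\til W_M$ and $u$ deep in $C$. The Iwahori factorization and Lemma \ref{tail} give
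\begin{gather*}
\vol(ImwI)=\mathrm{const}\cdot|\det(m|\LU^-)|\,[I_Mm_0I_M:I_M],\\
\int_\LG h^I(X)f^I(mwX)dX=|\det(m|\LU^-)|^{-1}\int_\LM h'(X)f'(m_0X)dX,
\end{gather*}
with a constant depending only on $C$ and $w$. Thus $m_0\mapsto\Psi_C(m_0w)$ is a constant multiple of the function $\Psi_0$ attached to $(M,h',f')$. So the cosets in $\til W_Mw$ together contribute a constant multiple of $J^M_y(h',f')$, where $y$ is the image of $wx$.
\end{proof}

\section{Shalika germs}

\subsection{A finite formula}

The first assertion of the next lemma, with its proof, comes from \cite[Sec. 3.3]{Ts22}.

\begin{lemma}\label{dim}
Every element of $\LG_v(\ge2)\otimes\bar F$ has an orbit of dimension at most $\tau(v)$. Suppose that a nilpotent orbit $\CO$ of dimension $\tau(v)$ meets $\LG_v(\ge2)$. Then $h_v$ depends only on the restriction of $\hat h$ to the closure of $\CO^\st$.
\end{lemma}

\begin{proof}
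If $N$ is such an element, then $\mathrm{ad}(N)$ maps $\LG_v(\ge r)$ into $\LG_v(\ge r+2)$. So its kernel has dimension at least $\sum_{r\le i<r+2}\dim\LG_v(i)$. The mean of this bound over $-2<r<0$ is $\dim\LG-\tau(v)$.

In the second situation, it follows that the geometric orbit of $\CO$ is dense in $\LG_v(\ge2)\otimes\bar F$. Take an automorphism of $\G_{\bar F}$ that inverts a maximal torus containing $\mathbf{S}$. It carries $\LG_v(\ge2)$ to $\LG_v(\le-2)$. It preserves every nilpotent orbit, because the neutral element of an $\mathfrak{sl}_2$-triple determines the orbit and is conjugate to its negative. Hence $\CO^\st$ meets $\LG_v(\le-2)$ in a dense subset. Finally, the Fourier transform of $h_v$ is a constant multiple of the function $N\mapsto\int_{\LG_v(<-2)}\hat h^I(N+Y)dY$ on $\LG_v(-2)$.
\end{proof}

For a nilpotent orbit $\CO$, let $\V(\CO)$ be the set of vertices $v$ such that $\tau(v)=\dim\CO$ and $\CO$ meets $\LG_v(\ge2)$. A {\it test function} for $\CO$ is the characteristic function of a compact open set that meets $\CO$ and no other nilpotent orbit of dimension at most $\dim\CO$. One exists for every $p$, since $\CO$ is open in the union of the nilpotent orbits of dimension at most $\dim\CO$.

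\begin{theorem}\label{finite}
Let $f$ be a test function for $\CO$. For every cuspidal $h$,
\[
\Gamma_\CO(h)=\mu_\CO(f)^{-1}\sum_{v\in\V(\CO)}\sum_{\omega\in\Omega}\fp Z_{v,\omega}.
\]
Explicitly, with $F_{v,\omega}$ given by (\ref{local}),
\begin{equation}\label{explicit}
Z_{v,\omega}=\sum_\sigma\ \sum_{\substack{u=\sum m_i\eta_i\in\Lambda\\0<m_i\le2}}\frac{F_{v,\omega}(u)\,e^{\omega(x+u)}}{\prod_{i:\,m_i>1}\big(1-q^{\tau_v(\eta_i)}e^{\bar\omega\eta_i}\big)},
\end{equation}
where $\sigma$ runs over the faces of Weyl chambers and the $\eta_i$ are long generators of $\sigma$.
\end{theorem}

\begin{proof}
The left sides of (\ref{Shalika}) and (\ref{expand}) agree. Comparing the coefficients of $n^0q^{n\dim\CO}$ gives
\[
\Gamma_\CO(h)\mu_\CO(f)=\sum_{\tau(v)=\dim\CO}\ \sum_\omega\fp Z_{v,\omega}.
\]
If a term is non-zero then $f_{v,\omega}\ne0$, so a conjugate of the support of $f$ meets $\LG_v(\ge2)$. A point of the intersection is nilpotent, and by Lemma \ref{dim} its orbit has dimension at most $\dim\CO$. That orbit must be $\CO$, so $v\in\V(\CO)$. Formula (\ref{explicit}) is (\ref{box}).
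\end{proof}

To compute $\Gamma_\CO(X)$ at a single elliptic $X$, take for $h$ the characteristic function of a small neighborhood of $X$, divided by its volume.

\subsection{Very elliptic elements}

In this subsection $\G$ is semisimple and simply connected, as in \cite{Ts22}. Any point of the building is conjugate to some $x\in\bar{\mathfrak{c}}$. For $d\in\R$, the group $L_x=G_x/G_{x,0+}$ acts on the Moy--Prasad quotient $V=\LG_{x,d}/\LG_{x,d+}$, and each $v\in\V$ gives a grading $V=\bigoplus V_v(i)$. We call $\phi\in V$ {\it very elliptic} if no $L_x$-conjugate of $\phi$ lies in $V_u(\ge0)$ for any non-zero $u\in\Lambda$. The elements considered in \cite{Ts22} have this property, by the proof of Theorem 2.1 there. Every parabolic subalgebra is $I$-conjugate to some $\LG_u(\ge0)$, so all lifts of a very elliptic element are elliptic.

Let $\mathbf{P}_v\subset\mathbf{L}_x$ be the parabolic subgroup of non-positive $v$-weights. It acts on $V_v(2)=V_v(\le2)/V_v(<2)$. We have the Hessenberg variety
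\[
\mathbf{H}_v(\phi)=\{l\in\mathbf{P}_v\bsl\mathbf{L}_x\;|\;l\phi\in V_v(\le2)\}.
\]
View $z\in V_v(2)$ as a coset in $\LG_v(2)$. Let $c_v(z)$ be the value of $\mu_\CO(f)^{-1}\sum_\omega\fp Z_{v,\omega}$ when $h_v$ is replaced in (\ref{local}) by $1_z/\vol(\LG_v(\ge2)\cap\LG_{x,d+})$. Put
\[
\bar c_v(z)=\frac1{\#L_x}\sum_{l\in\mathbf{P}_v(k)}c_v(lz).
\]
These numbers are given by the finite sum (\ref{explicit}) and do not involve $\phi$.

\begin{theorem}\label{hess}
For very elliptic $\phi$, the mean of $\Gamma_\CO$ over the lifts of $\phi$ is
\[
\sum_{v\in\V(\CO)}\ \sum_{l\in\mathbf{H}_v(\phi)(k)}\bar c_v\big(l\phi\bmod V_v(<2)\big).
\]
Under the hypotheses of \cite{Ts22}, this is the value of $\Gamma_\CO$ at every lift.
\end{theorem}

\begin{proof}
The mean is $\Gamma_\CO(h)$, where $h$ is the $G_x$-average of $1_{\phi+\LG_{x,d+}}/\vol(\LG_{x,d+})$. The Moy--Prasad lattices are sums of their intersections with the weight spaces, so
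\[
h_v=\sum_{z\in V_v(2)}\frac{\#\{l\in L_x\,|\,l\phi\in z+V_v(<2)\}}{\#L_x}\cdot\frac{1_z}{\vol(\LG_v(\ge2)\cap\LG_{x,d+})}.
\]
Substitute this in Theorem \ref{finite} and group the $l$ into $\mathbf{P}_v(k)$-cosets. For the last sentence, \cite[Theorem 3.9]{Ts22} shows that the germs do not depend on the lift.
\end{proof}

\subsection{The Fourier transform of a germ}

Theorem \ref{finite} and Lemma \ref{dim} show that $\Gamma_\CO(h)$ is the value at $\hat h$ of a distribution supported on the closure of $\CO^\st$. We now prove that this distribution is a measure on $\CO^\st$ itself.

Let $\CY$ be a union of stable nilpotent orbits of the same dimension $D$, and choose representatives $N_j$ of its $G$-orbits. Let $\|g\|$ be the largest absolute value of a matrix entry of $\Ad(g)^{\pm1}$ in some fixed basis. For $N\in\CY$ put
\[
\hgt(N)=1+\min\{\log_q\|g\|\;|\;N=gN_j\text{ for some }j\}.
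\]
Other choices change $\hgt$ by a bounded factor. So does replacing $N$ by $\varpi^2N$, or by $gN$ for a fixed $g$.

Every power of $\hgt$ is $\mu$-integrable on bounded subsets of $\CY$. Indeed, $\hgt$ is definable in the language of valued fields, and $\mu$ comes from an algebraic volume form on each orbit. By Denef's theorem on the rationality of definable $p$-adic integrals \cite{De84}, the series
\[
\sum_i\mu\{N\in\CY\cap\mathcal{L}\,|\,\hgt(N)=i\}\,t^i
\]
is rational for each lattice $\mathcal{L}$. Its coefficients tend to zero by \cite{Ra72}, so they decay exponentially.

We may therefore define, for $r\ge0$, the space $\W_r(\CY)$ of distributions on $\LG$ of the form $\rho\mu$, where $\rho$ is a locally constant function on $\CY$ with $\rho=O(\hgt^r)$. It is stable under $G$ and under dilation by $\varpi^2$. Put $\W_{-1}(\CY)=0$.

We recall the induction of orbits \cite{LS79}. Let $\mathbf{P}=\mathbf{M}\mathbf{U}$ be a parabolic subgroup and $\mathbf{O}'$ a geometric nilpotent orbit of $\mathbf{M}$. The induced orbit $\mathbf{O}$ is the one that meets $\mathbf{O}'+\LU$ in a dense subset. It is independent of $\mathbf{U}$, it has dimension $\dim\mathbf{O}'+2\dim\LU$, and induction is transitive. The intersection is a single $\mathbf{P}$-orbit, and the connected centralizer of each of its points lies in $\mathbf{P}$.

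For a Levi subgroup $M$ of a parabolic $F$-subgroup, let $\CY_M$ be the set of nilpotent elements of $\LM$ whose geometric orbit induces one of the orbits of $\CY$. Let $r(\CY)$ be the largest value of $\dim A_M/A$ with $\CY_M\ne\emptyset$, where $A_M$ is the maximal split central torus of $M$. Thus $r(\CO^\st)=0$ when $\CO$ is rigid.

\begin{lemma}\label{induce}
If $\rho\mu\in\W_r(\CY_M)$ and $g_0\in G$, then the distribution
\[
\varphi\longmapsto\int_I\int_{\CY_M}\int_\LU\rho(X)\,\varphi(ig_0(X+Y))\,dY\,d\mu(X)\,di
\]
belongs to $\W_r(\CY)$.
\end{lemma}

\begin{proof}
After conjugating $P$ we may take $g_0=1$. The set $\CY\cap(\CY_M+\LU)$ has full measure in $\CY_M+\LU$ and is a finite union of $P$-orbits. Let $Z_0=X_0+Y_0$ represent one of these, and let $X+Y\in PZ_0$. Write $X+Y=gZ_0$ with $\log\|g\|=O(\hgt(X+Y))$. Then $g\in P\cdot C_G(Z_0)$. Since $P\cap C_G(Z_0)$ has finite index in $C_G(Z_0)$, we may arrange that $g\in P$ with the same bound. The Levi component of $g$ carries $X_0$ to $X$. Therefore $\hgt(X)=O(\hgt(X+Y))$.

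Let $K\supset I$ be a special maximal compact subgroup. If $I$ is replaced by $K$ and $\rho$ by $1$, the integral is an induced distribution. This is a $G$-invariant measure carried by $\CY$, so it is at most a constant times $\mu$. Our measure is therefore bounded in absolute value by a constant times $\hgt^r\mu$. It is $I$-invariant and $I$ has open orbits on $\CY$, so its density is locally constant.
\end{proof}

\begin{lemma}\label{key}
Suppose that every nilpotent element in the support of $f$ whose orbit has dimension at most $D$ lies in $\CY$. Fix $j\ge0$, and let $\nu_x(\hat h)$ be the coefficient of $n^jq^{nD}$ in (\ref{expand}), for arbitrary $h\in C_c^\infty(\LG)$. Then $\nu_x=0$ if $\CY$ is empty, and $\nu_x\in\W_{r(\CY)}(\CY)$ otherwise.
\end{lemma}

\begin{proof}
As in the proof of Theorem \ref{finite}, a vertex contributes to $\nu_x$ only if $\tau(v)=D$ and $\CY$ meets $\LG_v(\ge2)$. By Lemma \ref{dim}, $\nu_x$ is supported on the closure of $\CY$. We may thus assume $\CY\neq\emptyset$. Put $r=r(\CY)$. We use induction on $\dim\G$.

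We first show that
\begin{equation}\label{cocycle}
g\nu_x-\nu_x\in\W_{r-1}(\CY)\qquad\text{for all }g\in G.
\end{equation}
Apply Theorem \ref{change}(2) to $h$ and $f_n$, and note that $(f_n)'=q^{2n\dim\LU}(f')_n$. It shows that $(\nu_{x'}-\nu_x)(\hat h)$ is a linear combination of the coefficients of $n^jq^{nD'}$ in various $J^M_y(h',(f')_n)$, where $D'=D-2\dim\LU$.

The function $f'$ satisfies the hypothesis of the lemma for $(M,\CY_M,D')$. To see this, let $X$ be a nilpotent element of its support whose $M$-orbit has dimension at most $D'$. Some point of $X+\LU^-$ lies in the support of $f^I$. That point is in the closure of the orbit induced from $X$, which has dimension at most $D$. So the point lies in $\CY$, its geometric orbit is the induced one, and $X\in\CY_M$.

If $\CY_M$ is empty, the term vanishes. Otherwise $r(\CY_M)\le r-1$, and by induction the term is the value at $\widehat{h'}$ of an element of $\W_{r-1}(\CY_M)$. Up to a constant, $\widehat{h'}(X)=\int_\LU\hat h^I(w^{-1}(X+Y))dY$. Lemma \ref{induce} now gives $\nu_{x'}-\nu_x\in\W_{r-1}(\CY)$. By Theorem \ref{change}(1), (\ref{cocycle}) holds whenever $g$ fixes some $x'\in\bar{\mathfrak{c}}$. Such elements generate $G$, since they include $I$, the simple affine reflections and the stabilizer of $\mathfrak{c}$. The $g$ satisfying (\ref{cocycle}) form a subgroup, so (\ref{cocycle}) is proved.

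The set $\CY$ is open in its closure and $\nu_x$ is $I$-invariant. So the restriction of $\nu_x$ to $\CY$ is $\rho\mu$ for an $I$-invariant function $\rho$. Fix a compact symmetric generating set of $G/A$. It is covered by finitely many cosets of $I$, so (\ref{cocycle}) gives
\[
\rho(gN)-\rho(N)=O(\hgt(N)^{r-1})
\]
uniformly for $g$ in this set, and the difference is zero if $r=0$. By the Cartan decomposition, any $g\in G/A$ is a product of $O(1+\log\|g\|)$ generators. Hence $N$ is reached from some $N_j$ in $O(\hgt(N))$ steps, through points of height $O(\hgt(N))$. It follows that $\rho=O(\hgt^r)$, so $\rho\mu\in\W_r(\CY)$.

It remains to show that $\delta=\nu_x-\rho\mu$ is zero. It is supported on nilpotent orbits of dimension less than $D$. By (\ref{cocycle}), $g\delta-\delta$ lies in $\W_r(\CY)$, and it vanishes on $\CY$, so it is zero. Thus $\delta$ is invariant, and hence a linear combination of the $\mu_{\CO'}$ with $\dim\CO'<D$.

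Let $T$ be the operator $T\nu(\varphi)=\nu(\varphi_\ell)$ on distributions. Replacing $\hat h$ by $(\hat h)_\ell$ turns $F_\omega(u,n)$ into $F_\omega(u,n+\ell)$, and so multiplies $Z_{v,\omega}$ by $q^{\ell\tau(v)}e^{\ell\bar\omega v}$. The polynomial $Q(n)$ that multiplies $q^{nD}$ in (\ref{expand}) therefore becomes $q^{\ell D}Q(n+\ell)$. Its degree is bounded, so some power $T'$ of $T-q^{\ell D}$ kills $\nu_x$. Then $T'\delta=-T'(\rho\mu)$ lies in $\W_r(\CY)$ and vanishes on $\CY$, so $T'\delta=0$. Since $T\mu_{\CO'}=q^{\ell\dim\CO'}\mu_{\CO'}$, we conclude that $\delta=0$.
\end{proof}

\begin{theorem}\label{mainthm}
For every nilpotent orbit $\CO$ there is a locally constant function $\rho_\CO$ on $\CO^\st$, with $\rho_\CO=O(\hgt^{r(\CO^\st)})$, such that
\[
\Gamma_\CO(h)=\int_{\CO^\st}\rho_\CO(N)\,\hat h(N)\,d\mu(N)
\]
for all cuspidal $h$. For every $h\in C_c^\infty(\LG)$ the integral converges absolutely and equals the finite sum in Theorem \ref{finite}. For every elliptic $X$ and every sufficiently large lattice $\mathcal{L}\subset\LG$,
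\[
\Gamma_\CO(X)=\int_{\CO^\st\cap\mathcal{L}}\rho_\CO(N)\,\psi(\langle X,N\rangle)\,d\mu(N).
\]
If $r(\CO^\st)=0$, in particular if $\CO$ is rigid, then $\rho_\CO$ is $G$-invariant.
\end{theorem}

\begin{proof}
Apply Lemma \ref{key} with $\CY=\CO^\st$, $j=0$ and $f$ a test function for $\CO$. The sum in Theorem \ref{finite} is $\nu_x(\hat h)/\mu_\CO(f)$, so we take $\rho_\CO=\rho/\mu_\CO(f)$. For the second formula, let $h$ be the characteristic function of $X+\mathcal{L}^\perp$ divided by its volume, where $\mathcal{L}^\perp$ is the dual lattice for $\psi(\langle\cdot,\cdot\rangle)$. Then $\hat h=\psi(\langle X,\cdot\rangle)1_{\mathcal{L}}$, and $\Gamma_\CO(h)=\Gamma_\CO(X)$ by local constancy. The last sentence follows from (\ref{cocycle}).
\end{proof}

\begin{corollary}\label{super}
Let $\G$ be semisimple. Then (\ref{intro2}) holds for every irreducible supercuspidal representation $\pi$ of $G$ and every matrix coefficient $m$ of $\pi$ with $m(1)=1$.
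\end{corollary}

\begin{proof}
Let $\mathcal{U}\subset\LG$ consist of the elements whose eigenvalues in a faithful representation are sufficiently small. This set is open, closed and invariant, and it contains all nilpotent elements. The exponential maps it homeomorphically onto an open and closed subset of $G$, and matches suitably normalized Haar measures. Let $P=MU$ be a parabolic subgroup and $X\in\LM$. Either $X+\LU$ misses $\mathcal{U}$, or it lies in $\mathcal{U}$ and is mapped onto $\exp(X)U$ with constant Jacobian. The integrals of $m$ over cosets of $U$ vanish when $P\ne G$. So $1_{\mathcal{U}}\cdot(m\circ\exp)$ is cuspidal, and it equals $\hat h$ for a cuspidal $h$.

Harish-Chandra's formula \cite{HC70} reads
\[
\Theta_\pi(\varphi)=\deg(\pi)\int_G\int_G\varphi(y)\,m(gyg^{-1})\,dy\,dg.
\]
It says that $\Theta_\pi\circ\exp=\deg(\pi)\hat\mu_h$ on $\mathcal{U}$. Hence $c_\CO(\pi)=\deg(\pi)\Gamma_\CO(h)$, and Theorem \ref{mainthm} applies.
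\end{proof}

\subsection{The minimal orbit}

Let $\G$ be split, adjoint and simple, not of type $A$, with highest root $\theta$. Let $b+1$ be its dual Coxeter number, so that $b\ge2$. The minimal stable orbit is a single $G$-orbit, of dimension $2b$. Let $\mathfrak{o}$ be the ring of integers of $F$, and give $\mathfrak{o}$ and $K=\G(\mathfrak{o})\supset I$ volume $1$. Take $\psi$ of conductor $\mathfrak{o}$, and normalize $\langle E_\theta,E_{-\theta}\rangle=1$ for a Chevalley basis. We use the invariant measure
\[
\mu_{\min}(f)=\int_K\int_Ff(y\cdot gE_\theta)\,|y|^{b-1}dy\,dg.
\]
Let $L$ be the centralizer of $\theta^\vee$. Write $W(t)$ and $W_L(t)$ for the Poincar\'e polynomials of the Weyl groups, $e_i$ for the exponents of $W_L$, and $\kappa$ for the index of the coroot lattice of $L$ in $\Lambda\cap\ker\theta$.

\begin{theorem}\label{minimal}
For the minimal orbit, Theorem \ref{mainthm} and Corollary \ref{super} hold with the constant weight
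\[
\rho_{\min}=\frac{W(q^{-1})}{W_L(q^{-1})}\cdot\frac{\kappa}{\prod_i(1-q^{e_i})}\cdot\frac{1-q^{-b}}{(1-q^{-1})(1-q^{b-1})}.
\]
\end{theorem}

\begin{proof}
Let $v\in\V(\CO)$ be dominant, so that $\theta(v)\ge2$. The $2b-2$ roots with $\alpha(\theta^\vee)=1$ fall into pairs with sum $\theta$. Each pair contributes at least $2$ to $\tau(v)$, and $\theta$ contributes $2$. Since $\tau(v)=2b$, all roots of $L$ vanish on $v$. Outside type $A$ this forces $v=t\theta^\vee$, and then $t=1$. So $\V(\CO)=W\theta^\vee$.

Take $v=\theta^\vee$. Cut $\V$ into the cones spanned by faces of Weyl chambers of $L$ in $\ker\theta$ together with $0$ or $\pm\theta^\vee$. The function $\tau_v$ is positive on the rays in $\ker\theta$, while $\tau_v(\theta^\vee)=2b-2$ and $\tau_v(-\theta^\vee)=-2b$. By (\ref{box}), the sum over each cone is therefore holomorphic at the origin, and $\fp$ is evaluation there. In other words, we simply sum geometric series formally.

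We may take $h$ and $f$ to be $K$-invariant and $\Omega=W$. Then $f_v=f_{v,\omega}$ is independent of $\omega$, and $h_v$ and $f_v$ are $\mathfrak{o}^\times$-invariant functions on $\LG_\theta=F$. Adding over $\omega$, over $W\theta^\vee$ and over $W_L$-orbits of $u$ assembles the Iwahori double cosets into $K$-double cosets. For $L$-dominant $u$ and large $n$, Macdonald's formula for their volumes gives, with $K_L=K\cap L$,
\[
\vol(Ka(u+nv)K)=\frac{W(q^{-1})}{W_L(q^{-1})}\,q^{2bn+b\theta(u)}\,[K_La(u)K_L:K_L].
\]
Fix $\theta(u)=j\in\Z$. The corresponding part of the extended affine Weyl group of $L$ consists of $\kappa$ cosets of its affine Weyl group. By Bott's formula for the Poincar\'e series of that group, the indices $[K_La(u)K_L:K_L]$ add up to $\kappa/\prod(1-q^{e_i})$. What remains is
\[
\sum_{j\in\Z}q^{bj}\int_Fh_v(y)f_v(\varpi^{-j}y)dy=\frac{\mu_{\min}(f)}{1-q^{-1}}\int_Fh_v(y)|y|^{-b}dy,
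\]
where the last integral is defined by analytic continuation. By Tate's functional equation, that integral equals $\frac{1-q^{-b}}{1-q^{b-1}}\mu_{\min}(\hat h)$. Now apply Theorem \ref{finite}.
\end{proof}

For example, let $\phi\in\LG(k)$ lie in no proper parabolic subalgebra defined over $k$. Let $\beta$ be the proportion of $k$-points of the projectivized orbit of $E_\theta$ on which $\langle\phi,\cdot\rangle$ vanishes. Then the mean of the minimal germ over the lifts of $\phi$ to $\LG(\mathfrak{o})$ is
\[
\rho_{\min}\Big(\frac{1-q^{-1}}{1-q^{-b}}+q^{b-1}(q\beta-1)\Big).
\]
The two terms come from $|y|\le1$ and $|y|=q$ in the integral $\mu_{\min}(\hat h)$.

\appendix
\section{Assumptions on $F$}

No argument above restricts the residue characteristic. Theorems \ref{brion} and \ref{change} do not use the characteristic of $F$ either. The formulas of Theorems \ref{finite} and \ref{hess} need the expansion (\ref{Shalika}), the existence of test functions, and the equality of $\dim\CO$ with the rank of $\mathrm{ad}(N)$ for $N\in\CO$. They therefore hold in positive characteristic whenever these facts do. Theorem \ref{mainthm} also uses Denef's theorem, and Corollary \ref{super} uses the exponential map. We have proved these two results only in characteristic zero.

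\end{document}
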